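\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{$\mathrm U(1)$-invariant special Lagrangian 3-folds:\\
classification and asymptotics of singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A real 3-fold in $\C^3$ is \emph{special Lagrangian} (SL) if it is calibrated by $\mathrm{Re}(dz_1\wedge dz_2\wedge dz_3)$, in the sense of Harvey and Lawson \cite{HL}. Singular SL 3-folds appear at the boundaries of moduli spaces in Calabi--Yau 3-folds, and in the fibrations that are expected to underlie Mirror Symmetry.

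This paper concerns SL 3-folds invariant under the $\mathrm U(1)$-action
\begin{equation}\label{act}
(z_1,z_2,z_3)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2,z_3).
\end{equation}
Joyce \cite{J1,J2,J3} studied those of the form
\begin{equation}\label{graph}
N=\bigl\{|z_1|=|z_2|,\quad z_1z_2=v(x,y)+iy,\quad z_3=x+iu(x,y)\bigr\}
\end{equation}
with $u,v$ continuous. For these the SL condition is
\begin{equation}\label{CR}
u_x=v_y,\qquad v_x=-2(v^2+y^2)^{1/2}u_y,
\end{equation}
and $N$ is singular over the zeroes of $v(x,0)$. The main results of \cite{J3} give a rough classification of these points. Unless $N$ is a union of two nonsingular 3-folds they are isolated, each has a \emph{multiplicity} $n\in\{1,2,\ldots\}$ and one of two types, and all cases occur. Joyce announced without proof that for $n\ge2$ the tangent cone is a pair of planes meeting in a line. In \cite[\S9.4]{J3} he noted that his examples could not serve as local models while their asymptotic behaviour was unknown.

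There has since been progress on such tangent cones without symmetry. Collins and Li \cite{CL} proved uniqueness for certain cylindrical cones whose cross-section has connected link. Li \cite{Li} recently proved uniqueness for a class of cones in $\C^3$ which includes two planes meeting in a line. Ye \cite{Ye} constructed isolated singularities with cylindrical tangent cones in $\C^m$ for $m\ge4$. These results do not describe the singularities of \cite{J3} beyond the tangent cone.

We shall find the exact leading behaviour at every isolated singular point in Joyce's class. We shall also drop the hypothesis \eqref{graph}, and treat every invariant SL integral current that has such a pair of planes, with multiplicity one, as a tangent cone. It turns out that \eqref{graph} misses infinitely many singularities. In the complete list the multiplicity takes the values
\[
n=1,\ \tfrac32,\ 2,\ \tfrac52,\ 3,\ \ldots.
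\]
The value $n=1$ occurs exactly when the tangent cone is a Harvey--Lawson $T^2$-cone. For $n>1$ write $n=k-1+\nu/2$, with $k\ge2$ an integer and $\nu\in\{1,2\}$. Then $N$ consists of two sheets, joined by thin necks along $\nu$ of the two rays in which the tangent planes meet. After a rotation, the size of the neck at position $x$ is measured by $v(x,0)$, and we prove that as $x\to0$
\begin{equation}\label{intro}
v(x,0)\sim\begin{cases}
\pm4e^{-3}\,x^2\exp\bigl(-\sqrt{2\nu\log(1/|x|)}\,\bigr),&k=2,\\[2pt]
\pm\Lambda\,x^k\bigl(\log(1/|x|)\bigr)^{-1-\nu/(k-2)},&k\ge3,
\end{cases}
\end{equation}
with $\Lambda>0$. The shape of the two sheets is given by the Legendre polynomial of degree $k$. Every case occurs. At the new singularities, those with $\nu=1$, $N$ is a topological manifold. These results are collected in Theorem \ref{final}.

Section \ref{s2} reviews what we need from earlier work. In \S\ref{s3} we introduce solutions of \eqref{CR} which may jump across the $x$-axis, and extend Joyce's isolatedness theorem to them. Section \ref{s4} finds their tangent cones; in particular it gives a different proof of the invariant case of Li's theorem for two planes. Section \ref{s5} proves \eqref{intro}, and \S\ref{s6} constructs the singularities of half-integer multiplicity.

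Several of our tools are borrowed. Counting singular points by positive intersections follows Joyce \cite{J3} and Taubes \cite{Ta}. We use a three-ball argument in the manner of Simon \cite{Si}, and Zalcman's rescaling \cite{Za}. The matching in \S\ref{s54} is a rigorous nonlinear version of slender body theory \cite{Hi}. A logarithmic contribution from the necks also drives the argument of \cite{Li}.

\section{Review of known results}\label{s2}

\subsection{The equations and their symmetries}

The coordinates $x,y,u,v$ of \eqref{graph} identify $\{|z_1|=|z_2|\}/\mathrm U(1)$ with $\R^4$. Put $\rho=(v^2+y^2)^{1/2}$, and let $F=\{\rho=0\}$ be the plane of fixed points. Off $F$, let $J$ be the almost complex structure with $(1,0)$-forms $\sqrt{2\rho}\,dx+i\,dy$ and $\sqrt{2\rho}\,du+i\,dv$. An invariant 3-fold in $\{|z_1|=|z_2|\ne0\}$ is SL exactly when its image is $J$-holomorphic. Its volume is then $2\pi$ times the integral of the compatible symplectic form $dx\wedge dy+du\wedge dv$.

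For a graph the condition is \eqref{CR}, which implies $(v_x/\rho)_x+2v_{yy}=0$. Where $\rho$ is bounded above and away from zero, the De Giorgi--Nash and Schauder estimates therefore control all derivatives of $u,v$. We use this without comment.

The equations are preserved by translations in $x$ and $u$, by $(u,v)\mapsto(-u,-v)$, by $(x,u)\mapsto(-x,-u)$, and by the dilations
\[
u^r(x,y)=r^{-1}u(rx,r^2y),\qquad v^r(x,y)=r^{-2}v(rx,r^2y).
\]
The matrix $\mathrm{diag}(e^{i\phi/2},e^{i\phi/2},e^{-i\phi})\in\mathrm{SU}(3)$ induces the \emph{rotation}
\[
\mathcal R_\phi:\bigl((x,y),(u,v)\bigr)\mapsto\bigl((x,y)\cos\phi+(u,v)\sin\phi,\ (u,v)\cos\phi-(x,y)\sin\phi\bigr),
\]
whose first component we call $\pi_\phi$. Finally there is the involution $\iota(x,y,u,v)=(x,-y,u,-v)$. The difference between a solution and its image $(u',v')$ under $\iota$ is
\[
\Phi=(U,V),\qquad U=u(x,y)-u(x,-y),\quad V=v(x,y)+v(x,-y).
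\]
It satisfies $U_x=V_y$ and $V_x=-2\rho U_y+\beta V$, where $\beta=-2u'_y(v+v')/(\rho+\rho')$. Inspecting the lowest terms of a Taylor series, as in \cite[Prop.~4.8]{J3}, gives the following.

\begin{lem}\label{local}
Let $U,V$ be real analytic on a connected open set, with $U_x=V_y$ and $V_x=-\lambda^2U_y+\beta V$ for smooth $\lambda>0$ and $\beta$. Suppose $(U,V)=(c,0)$ at $(x_0,y_0)$ but not identically, and put $\lambda_0=\lambda(x_0,y_0)$. Then $\lambda_0(U-c)+iV$ is, to leading order, a nonzero multiple of a positive power of $\lambda_0(x-x_0)+i(y-y_0)$. So the point is an isolated solution of $(U,V)=(c,0)$ with positive local degree, and $U$ decreases along some arc of $\{V=0\}$ leaving it. If $\beta=0$ the same applies at every value of $(U,V)$.
\end{lem}

\subsection{Results of Joyce and Bryant}

We refer to \cite[Def.~4.20]{J3} for the definition of a \emph{singular solution} of \eqref{CR}. We need these facts \cite[Cor.~4.2, Th.~4.12, \S4.6, Cor.~6.17, Th.~8.2]{J3}.

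\begin{thm}[Joyce]\label{joyce}
{\rm(a)} A singular solution is continuous, and is a real analytic solution of \eqref{CR} away from the zeroes of $v(x,0)$. The function $v$ obeys the maximum and minimum principles on every subdomain.

{\rm(b)} On an ellipse symmetric about the $x$-axis, the equation $\pd_x\arsinh(f_x/|y|)+2f_{yy}=0$ has a unique $C^1$ weak solution with given smooth boundary values, and $(u,v)=(f_y,f_x)$ is a singular solution.

{\rm(c)} If $\Phi\not\equiv0$, each interior zero of $v(x,0)$ is an isolated zero of $\Phi$. Its local degree, called the multiplicity, is positive.
\end{thm}

The invariant SL cones were found by Joyce and Haskins \cite{Ha}. We quote \cite[Th.~4.3, Th.s~5.1, 5.2, Prop.s~5.3--5.5]{J3} and the proof of \cite[Th.~5.6]{J3}.

\begin{thm}\label{cones}
The support of an invariant SL cone, as a locally integral current, is a finite union of cones of the following kinds.
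\begin{itemize}
\item[\rm(a)] The planes $\Pi^\phi_\pm$. Their images in $\R^4$ are $\mathcal R_{-\phi}\{u=v=0,\ \pm y\ge0\}$.
\item[\rm(b)] The two Harvey--Lawson cones, which have density $\pi/\sqrt3$ and are preserved by the rotations. They are the graphs of continuous maps $\pm(u^{HL},v^{HL})$. Here $u^{HL}$ is odd in $y$ and has the sign of $-y$, and $v^{HL}$ is even in $y$ and has the sign of $x$.
\item[\rm(c)] Further cones, with at least two points over a generic $(x,y)$.
\end{itemize}
In {\rm(b)} and {\rm(c)}, $\mathrm{Re}(z_1z_2z_3)=vx-uy$ vanishes only at the vertex.
\end{thm}

\begin{thm}[Bryant \cite{Br}]\label{bryant}
A nonsingular real analytic arc in $F$ lies locally in exactly two nonsingular invariant SL 3-folds, and $\iota$ exchanges them.
\end{thm}

\section{A class of solutions with slits}\label{s3}

\subsection{Generalized solutions and currents}

\begin{dfn}
Let $S$ be an open rectangle centred on the $x$-axis. Let $v:S\to\R$ be bounded and continuous, and put $t(x)=v(x,0)$ and $K=\{(x,0):t(x)=0\}$. Let $u:S\setminus K\to\R$ be bounded. We call $(u,v)$ a \emph{generalized solution} if it is real analytic and satisfies \eqref{CR} on $S\setminus K$. We write $\Sigma\subset\R^4$ for its graph over $S\setminus K$, and $N\subset\C^3$ for the closure of the preimage of $\Sigma$. For $y\neq0$ we put $w=\arsinh(v/|y|)$, so that $w_x=-2u_y$.
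\end{dfn}

Nothing is required of $u$ along $K$. Singular solutions are examples.

\begin{lem}\label{degone}
Let $\Sigma$ be a bounded $J$-holomorphic curve, closed in $(S\times\R^2)\setminus F$, possibly with singular points and positive multiplicities. Suppose its projection to $S$ has degree one over a point with $y>0$ and over a point with $y<0$. Then $\Sigma$ is the graph of a generalized solution.
\end{lem}

\begin{proof}
The projection is proper over $y>0$ and over $y<0$. Its fibres are $J$-holomorphic, and $\Sigma$ contains no open piece of one, being closed and bounded. By positivity of intersections the projection is open, with positive local degrees. So it is one-to-one with local degree one over $y\ne0$, and hence everywhere by openness. Thus $\Sigma$ is the graph of a smooth, and so real analytic, solution over an open set $S\setminus K$, with $K$ in the $x$-axis. Limit points of $\Sigma$ over $K$ lie in $F$, so $v\to0$ at $K$.
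\end{proof}

\begin{cor}\label{rot}
Let $(u,v)$ be a generalized solution on $S=(-1,1)^2$. Suppose $|\pi_\phi-c\,(x,y)|<|c|/10$ on $\Sigma$ for some $c\ne0$. Then the part of $\mathcal R_\phi\Sigma$ over $\frac c2S$ is the graph of a generalized solution. It includes the image of the part of $\Sigma$ over $\frac13S$.
\end{cor}

\begin{proof}
This part is closed off $F$ and bounded. It has degree one over $(0,\pm c/4)$, by a homotopy from $\pi_\phi$ to $c\,(x,y)$ on discs about $(0,\pm\frac14)$.
\end{proof}

\begin{prop}\label{current}
Let $T$ be an invariant SL integral current without boundary near $0$. Suppose that $\Pi^0_+\cup\Pi^0_-$, with multiplicity one, is a tangent cone at $0$. Then near $0$, $T$ is the 3-fold $N$ of a generalized solution, with multiplicity one.
\end{prop}

\begin{proof}
The moment map $|z_1|^2-|z_2|^2$ has zero derivative along $T$. So almost all its slices vanish, and the part of $T$ between two generic levels is an SL current without boundary. By the monotonicity formula, only boundedly many disjoint such parts can meet a small ball. Hence the moment map takes finitely many values on the support near $0$, and by continuity it vanishes there.

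Off $F$, then, $T$ is the lift of a positive $J$-holomorphic integral cycle. By Rivi\`ere and Tian \cite{RT} such a cycle is a $J$-holomorphic curve with multiplicities. Dilate $T$ until it is close to the cone on a large ball, as a current and in Hausdorff distance. Then Lemma \ref{degone} applies to the part where $|x|,|y|,|u|,|v|<1$.
\end{proof}

\subsection{Behaviour along the $x$-axis}

The next lemma extends \cite[Th.~6.11]{J3} to generalized solutions.

\begin{lem}\label{slit}
Suppose $t=0$ on an open interval. Then the restrictions of $u,w$ to $y>0$ extend real analytically across it, and are determined by $u(x,0+)$. The corresponding sheet of $N$ is nonsingular. The same holds for $y<0$.
\end{lem}

\begin{proof}
After translating and dilating we may work on $|x|\le1$, $0\le y\le1$. Put $\bar v=My(2-y)(1-x^2)^{-2}$, where $M>\max(6,\sup|v|)$. Then $0\le\bar v_{xx}\le24(1-x^2)^{-2}\bar v$. If $v-\bar v$ had a positive maximum it would be interior, and there
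\[
0=\frac{v_{xx}}\rho-\frac{vv_x^2}{\rho^3}+2v_{yy}\le\frac{\bar v_{xx}}{\bar v}+2\bar v_{yy}\le\frac{24-4M}{(1-x^2)^2}<0 .
\]
So $v\le\bar v$, and likewise $-v\le\bar v$. Hence $w$ is locally bounded.

Write $y=|\zeta|^2/2$ with $\zeta\in\R^4$. The equation $w_{xx}+2(y\sinh w)_{yy}=0$ becomes
\[
w_{xx}+\mathrm{div}_\zeta(\cosh w\,\nabla_\zeta w)=0 .
\]
This is uniformly elliptic, and the line $\zeta=0$ has zero capacity. So $w$ extends to a weak solution in $\R^5$, which is H\"older continuous and then real analytic. Being $\mathrm O(4)$-invariant, it is analytic in $(x,y)$. So is $u$, as $u_x=(y\sinh w)_y$ and $u_y=-w_x/2$. These two equations determine the Taylor coefficients in $y$ of $u$ and $w$ recursively from $u(x,0+)$. Finally, the sheet has the analytic parametrization $(h\zeta,h\bar\zeta,x+iu)$, where now $\zeta\in\C$ and $2h^2=i+\sinh w$.
\end{proof}

\begin{lem}\label{cont}
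The function $u$ extends continuously to the $x$-axis from each side.
\end{lem}

\begin{proof}
The limit values of $u$ from one side at a point of $K$ form a compact interval. Suppose it has positive length. We may take the point to be the origin and $S=(-1,1)^2$. By Corollary \ref{rot}, a small rotation $\mathcal R_\phi$ with $\phi\neq0$ gives a new generalized solution. The closure of its graph contains a segment of the line $u=x\cot\phi$ in $F$, so its function $t$ vanishes on an interval.

By Lemma \ref{slit}, the closure of the graph over this interval consists of two analytic arcs. One of them must contain a piece of the segment. By the uniqueness in Lemma \ref{slit}, its sheet is $(u,v)=(x,y)\cot\phi$. Rotating back, $\Sigma$ contains an open piece of $\{x=y=0\}$, which is absurd.
\end{proof}

\subsection{Isolated singular points and their multiplicities}

From now on $S$ contains the origin, and we regard $\Phi$ as a continuous map on $y\ge0$. At each point of the axis either $t=0$, or $u$ is continuous and $U=0$. So $\Phi$ maps the axis into the cross $\{UV=0\}$.

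\begin{thm}\label{isol}
Let $(u,v)$ be a generalized solution with $\Phi\not\equiv0$. The following hold in a small half-disc about the origin.
\begin{itemize}
\item[\rm(a)] There is $M$ such that for almost all small $c>0$, at most $M$ points have $V=0$ and $|U|=c$.
\item[\rm(b)] $\Phi$ has no zero other than the origin. Each of the two open half-axes is either a \emph{neck}, on which $t\ne0$, or a \emph{slit}, on which $t=0$ and $U\ne0$.
\end{itemize}
\end{thm}

\begin{proof}
The zeroes of $\Phi$ in $y>0$ are isolated by Lemma \ref{local}. By the uniqueness in Lemma \ref{slit}, $\Phi$ vanishes on no interval of the axis. So there is a rectangle $S'=[x_1,x_2]\times[0,y_1]$, with $x_1<0<x_2$, such that $|\Phi|>c_0>0$ on its three upper sides. The degree of $\Phi|_{S'}$ is constant on each open quadrant of the disc of radius $c_0$. Let $M$ be the sum of these four degrees.

Consider a point of $S'$ with $V=0$ and $|U|=c\in(0,c_0)$. If it lies on the axis then $t=0$ nearby, so $\Phi$ is analytic up to the axis there. In all cases the Jacobian at the point is $U_x^2+2\rho U_y^2$. By Sard's theorem for $U$ and for $U(\cdot,0)$, for almost every $c$ this is positive at all such points. They are then finite in number. For small $\delta>0$, each contributes $+1$ to the degree over at least one of the four points $(\pm c,\pm\delta)$, and these have no other preimages. This proves (a).

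Each zero of $\Phi$ in the interior of $S'$ has points with $V=0$, $|U|=c$ near it, for all small $c$. Each component of $\{x\in(x_1,x_2):U(x,0)\ne0\}$, other than the whole interval, also contains such points. By (a) there are finitely many of these zeroes and components. So on a short interval $(0,\eta)$ either $U(x,0)$ never vanishes, and we have a slit, or it vanishes identically.

In the second case $u$ is continuous across $(0,\eta)$, and $t\ne0$ on a dense subset. Take a thin ellipse meeting the axis at two points of this subset. On it $v\,dx+u\,dy=df$, where $f$ is $C^1$ and is smooth near the boundary. Since $w$ is integrable and $u$ is continuous, $w_x+2u_y=0$ holds weakly. So $(u,v)$ is a singular solution on the ellipse, by Theorem \ref{joyce}(b). By Theorem \ref{joyce}(c) and the symmetry of $\Phi$, each zero of $t$ in $(0,\eta)$ has points with $y\ge0$, $V=0$, $|U|=c$ near it, for all small $c$. By (a) there are finitely many such zeroes, so we have a neck. The negative half-axis is treated in the same way.
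\end{proof}

\begin{dfn}
Let $\nu\in\{0,1,2\}$ be the number of necks, with $\nu=0$ if $\Phi\equiv0$. If $\nu\geq1$, the \emph{multiplicity} $n$ is defined by saying that $\Phi$ turns through the angle $n\pi$ along a small positively oriented upper semicircle.
\end{dfn}

If $\nu=2$ then $(u,v)$ is a singular solution near the origin, by the last proof, and $n$ is Joyce's multiplicity. If $\nu=1$ then $n\in\frac12+\mathbb Z$. If $\nu=0$ then by Lemma \ref{slit}, $N$ is locally a union of two nonsingular 3-folds.

\subsection{A linear estimate}

We regard a function on either half-plane $\pm y>0$ as an axially symmetric function of $(x,\zeta)\in\R\times\R^2$, where $|\zeta|^2=2|y|$. Then Lebesgue measure is $2\pi\,dx\,dy$, the Laplacian is $\pd_x^2+2\pd_y|y|\pd_y$, and the distance to the origin is $R=(x^2+2|y|)^{1/2}$. The homogeneous harmonic polynomials are the multiples of
\[
Z_k=R^k\,\mathsf P_k(x/R),
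\]
where $\mathsf P_k$ is the Legendre polynomial. Note that $Z_k(x,0)=x^k$ and $Z_2=x^2-|y|$.

\begin{lem}\label{moser}
Let $\mathcal O$ be a rectangle cut along an interval of the $x$-axis, possibly empty, or else one half of a completely cut rectangle. Suppose $|y|\le\sigma\le C_0$. Let $h$ be bounded and of class $H^1$ away from the origin, with
\begin{equation}\label{weak}
\int_{\mathcal O}h_x\chi_x+2(\sigma h_y+b)\chi_y=0
\end{equation}
for all bounded $\chi\in H^1(\mathcal O)$ vanishing near the origin and near the sides of the rectangle. Then on any smaller rectangle $\mathcal O'$:
\begin{itemize}
\item[\rm(a)] $\int_{\mathcal O'}(h_x^2+\sigma h_y^2)\le C\int_{\mathcal O}(h^2+b^2/\sigma)$.
\item[\rm(b)] If $b^2\le\beta^2\sigma|y|^{\gamma-1}$ for constants $\beta>0$ and $0<\gamma\le1$, then $\sup_{\mathcal O'}h\le C(\|h_+\|_{L^2(\mathcal O)}+\beta)$.
\end{itemize}
Here $C$ depends only on $C_0$, $\gamma$ and the rectangles.
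\end{lem}

\begin{proof}
Points have zero capacity in the plane, so $\chi$ need not vanish near the origin. Taking $\chi=\eta^2h$ for a cutoff function $\eta$ gives (a), and $\chi=\eta^2h_+$ gives the same for $h_+$.

For $f$ supported in a fixed ball of $\R^3$, the integral $\int|\nabla f|^2$ controls $\|f\|_{L^6}^2$. By Sobolev's inequality on each slice it also controls $\int f^2|\zeta|^{-\alpha}$ for each $\alpha<2$. H\"older's inequality then gives some $q>2$ with
\[
\Bigl(\int|f|^q|y|^{\gamma-1}\Bigr)^{2/q}\le C\int(f_x^2+|y|f_y^2)
\]
on each half-plane. Put $\bar h=h_++\beta$, and take $\chi=\eta^2(\bar h^{p-1}-\beta^{p-1})$ with $p\ge2$. As $|b|\sigma^{-1/2}\le\bar h|y|^{(\gamma-1)/2}$, the function $f=\eta\bar h^{p/2}$ satisfies
\[
\int(f_x^2+|y|f_y^2)\le Cp^2\|\eta\|_{C^1}^2\int_{\mathrm{supp}\,\eta}\bar h^p|y|^{\gamma-1}.
\]
Moser iteration bounds $\sup\bar h$ by the $L^2$ norm of $\bar h$ for the measure $|y|^{\gamma-1}dx\,dy$. That norm is controlled by the weighted Sobolev inequality and (a) for $h_+$.
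\end{proof}

Suppose $\nu\ge1$ and $0\in N$. Then $u$ is continuous at the origin, $u(0,0)=t(0)=0$, and $N\setminus\{0\}$ is nonsingular near $0$. Equation \eqref{weak} holds with $h=u$, $\sigma=\rho$ and $b=0$ if we cut along the slit, since $v_x=0$ there. So the volume $2\pi\int(1+u_x^2+2\rho u_y^2)$ is finite near $0$. A flat 2-chain supported at a point vanishes. Hence $N$ is an SL integral current without boundary near $0$.

\section{Tangent cones at singular points}\label{s4}

In \S\ref{s4} and \S\ref{s5}, $(u,v)$ is a generalized solution with $\nu\ge1$, and $0$ is a singular point of $N$.

Call $\phi$ \emph{admissible} if $\mathcal R_\phi\Sigma$ agrees near $0$ with the graph of a generalized solution. We refer to this solution as the \emph{frame} $\phi$. It again has $\nu\ge1$. For otherwise $\Sigma$ would consist near $0$ either of one half-sheet, making $N$ nonsingular, or of two, making $\Sigma$ locally disconnected. In fact $\nu$ is unchanged, since $N\setminus\{0\}$ contains $4-2\nu$ arcs of fixed points ending at $0$. If $\nu=2$ then $n$ is also unchanged, being the local intersection number of $\overline\Sigma$ and $\iota\overline\Sigma$.

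By Corollary \ref{rot} the admissible angles form an open set. Moreover $\pi_\phi$ is injective on a neighbourhood of $0$ in $\Sigma$ which is locally independent of $\phi$.

\begin{lem}\label{blow}
Every sequence $r_j\to0$ has a subsequence for which one of the following holds, with locally uniform convergence.
\begin{itemize}
\item[\rm(i)] $(u^{r_j},v^{r_j})\to\pm(u^{HL},v^{HL})$, and $\nu=2$, $n=1$.
\item[\rm(ii)] For some $\psi$, every $\phi\not\equiv\psi+\frac\pi2\pmod\pi$ is admissible, and in the frame $\psi$ we have $(u^{r_j},v^{r_j})\to0$.
\end{itemize}
\end{lem}

\begin{proof}
Pass to a subsequence giving a tangent cone, and let $\Sigma_\infty\subset\R^4$ be the image of its support. The dilates of $\Sigma$ converge to $\Sigma_\infty$ locally in Hausdorff distance. By Theorem \ref{cones} we can choose an admissible frame in which $\Sigma_\infty$ meets $\{x=y=0\}$ only at $0$. By homogeneity, $\Sigma_\infty$ is then bounded over each rectangle.

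The graph of $(u^{r_j},v^{r_j})$ over a rectangle is connected and accumulates at $0$. So it is bounded uniformly in $j$, and a subsequence converges smoothly on $y\ne0$. Thus $\Sigma_\infty$ is a single-valued graph there, and the cone has multiplicity one. By Theorem \ref{cones} it is the graph of $\pm(u^{HL},v^{HL})$, or of $\alpha_\pm\cdot(x,y)$ on $\pm y>0$. In the second case $\alpha_+=\alpha_-$, because the graph over a vertical segment crossing a neck is connected, and so is its limit.

In both cases $\Sigma_\infty$ is the graph of a continuous map, so the convergence is locally uniform. In the first case $\Sigma_\infty$ is preserved by rotations, so we may use the original frame. Also $\Phi^{r_j}\to\pm2(u^{HL},v^{HL})$, which gives $\nu=2$ and $n=1$. In the second case Corollary \ref{rot} applies to $(u^{r_j},v^{r_j})$ for large $j$ whenever $\cos\phi+\alpha_+\sin\phi\ne0$. This gives (ii).
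\end{proof}

The counting in Theorem \ref{isol} yields a Harnack inequality.

\begin{lem}\label{harnack}
Suppose $(u^{r_j},v^{r_j})\to0$ locally uniformly. Then $|\nabla\Phi^{r_j}|\le C|\Phi^{r_j}|$ on each compact subset of $\{y>0\}$, uniformly for large $j$.
\end{lem}

\begin{proof}
Suppose this fails inside a closed disc $\mathcal D\subset\{y>0\}$. Let $p_j$ maximize $\dist(\cdot,\pd\mathcal D)\,|\nabla\Phi^{r_j}|/|\Phi^{r_j}|$, and let $M_j\to\infty$ be the value of $|\nabla\Phi^{r_j}|/|\Phi^{r_j}|$ at $p_j$. The maps
\[
\Psi_j(p)=\Phi^{r_j}(p_j+p/M_j)\big/|\Phi^{r_j}(p_j)|
\]
satisfy $|\nabla\Psi_j|\le2|\Psi_j|$ on discs exhausting the plane, and $|\nabla\Psi_j(0)|=1$. A subsequence converges in $C^1$ to an entire solution of $U_x=V_y$, $V_x=-\lambda^2U_y$, with $\lambda>0$ constant.

So $\lambda U+iV$ is a nonconstant, nowhere vanishing entire function of $z=\lambda x+iy$ with bounded logarithmic derivative. It is therefore $e^{\alpha z+\beta}$ with $\alpha\ne0$. Hence the limit takes the value $(1,0)$ at infinitely many points, with nonzero Jacobian. So for large $j$ there is an interval of small $c>0$ for which $\Phi=(c,0)$ has more than $M$ solutions near the origin. This contradicts Theorem \ref{isol}(a).
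\end{proof}

\begin{thm}\label{tangent}
One of the following holds.
\begin{itemize}
\item[\rm(i)] $\nu=2$, $n=1$, and $(u^r,v^r)\to\pm(u^{HL},v^{HL})$ locally uniformly as $r\to0$.
\item[\rm(ii)] The only tangent cone is $\Pi^\psi_+\cup\Pi^\psi_-$ with multiplicity one, for some $|\psi|<\frac\pi2$. The angle $\psi$ is admissible and $\psi+\frac\pi2$ is not. In the frame $\psi$, $(u^r,v^r)\to0$ locally uniformly.
\end{itemize}
\end{thm}

\begin{proof}
All tangent cones have the same density. So if case (i) of Lemma \ref{blow} occurs once then it always does, with the sign fixed by that of $t$. Suppose it never occurs. It suffices to find an inadmissible angle, since this determines $\psi$ modulo $\pi$, and $0$ is admissible.

Suppose that all angles are admissible. By compactness, all the maps $\pi_\phi$ are injective on one neighbourhood of $0$ in $\Sigma$. So for distinct points of it the differences $(\Delta x,\Delta y)$ and $(\Delta u,\Delta v)$ are never parallel. The space of pairs of distinct points is connected, so $\Delta x\Delta v-\Delta y\Delta u$ has constant sign. Taking $\Delta x=0$ shows that in every frame $U$ has constant sign for $y>0$, and $|U|$ increases with $y$.

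Given $r_j\to0$, pass to a subsequence and a frame as in Lemma \ref{blow}(ii), and put $c_j=|\Phi^{r_j}(0,1)|$. By Lemma \ref{harnack} we may assume that $\Phi^{r_j}/c_j$ converges on $y>0$. The limit $(U^\infty,V^\infty)$ is a nonzero solution of $U_x=V_y$, $V_x=-2yU_y$. So $U^\infty$ is harmonic on $\R^3$ minus the axis, has one sign, and is locally bounded near the axis by monotonicity. By Liouville's theorem it is constant, and then so is $V^\infty$.

Let $\Sigma^r$ be the dilated surface, and put
\[
d(r)=\max\bigl\{\dist(p,\iota\Sigma^r):p\in\Sigma^r,\ \rho=1,\ |z_3|\le1\bigr\}.
\]
This does not depend on the frame. The slopes of the graphs tend to zero off the axis, so $d(r_j)\sim c_j|(U^\infty,V^\infty)|$ and $d(r_j/2)\sim c_j|(2U^\infty,4V^\infty)|$. As the sequence was arbitrary, $d(r)\to0$ and $\liminf d(r/2)/d(r)\ge2$. This is impossible.
\end{proof}

\section{Asymptotic behaviour at singular points}\label{s5}

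We now assume case (ii) of Theorem \ref{tangent}, and work in the frame $\psi$. When $\nu=1$, the multiplicity is understood to be computed in this frame. We call a generalized solution \emph{symmetric} if its map $\Phi$ vanishes.

\begin{thm}\label{main}
We have $n=k-1+\nu/2$ for an integer $k\ge2$. After possibly changing the sign of $(u,v)$, the following hold.

{\rm(a)} Along each neck, with $s=\log(1/|x|)$,
\begin{align*}
v(x,0)&=4e^{-3}\,x^2e^{-\sqrt{2\nu s}}\,\bigl(1+O(s^{-1/2}\log^3s)\bigr)&&\text{if }k=2,\\
v(x,0)&=\Lambda\,x^ks^{-1-\nu/(k-2)}\bigl(1+O(s^{-1}\log s)\bigr)&&\text{if }k\ge3,
\end{align*}
for some $\Lambda>0$.

{\rm(b)} With $s=\log(1/R)$, put $A_0=4e^{-3}\sqrt{2\nu s}\,e^{-\sqrt{2\nu s}}$ if $k=2$, and $A_0=(k-2)\Lambda s^{-\nu/(k-2)}$ if $k\ge3$. There is a symmetric solution $(\hat u,\hat v)$, with $\hat u(x,0)$ a polynomial of degree less than $k$, such that as $R\to0$
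\[
v-\hat v=A_0\bigl(y\,\pd_yZ_k+o(R^k)\bigr),\qquad u-\hat u=O(A_0R^{k-1}).
\]
In each region $|y|\ge\eta x^2$ with $\eta>0$, $u-\hat u=-\frac12\sgn(y)A_0\bigl(\pd_xZ_k+o(R^{k-1})\bigr)$.
\end{thm}

The proof takes up the rest of the section.

\subsection{A potential and its order of vanishing}

For $\pm y\ge0$ define
\[
g(x,y)=-2\int_0^xu(x',0\pm)\,dx'+\int_0^yw(x,y')\,dy'.
\]
Then $g_x=-2u$ and $g_y=w$. The function $g$ is continuous across necks, it is of class $H^1$ on a rectangle cut along the slit, and $g=o(R^2)$.

Let $p$ be a polynomial with $p(0)=p'(0)=0$. Theorem \ref{bryant} and Proposition \ref{current} give a symmetric solution $(\hat u,\hat v)$ with $\hat u(x,0)=p(x)$. By Lemma \ref{slit} its potential $\hat g$ is an analytic function of $(x,|y|)$, and $\hat g=O(R^3)$. Adding $cx^{j-1}$ to $p$, where $j\ge3$, changes $\hat g$ by
\begin{equation}\label{change}
-(2c/j)Z_j+O(R^{j+1}),
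\end{equation}
because the terms of lowest order in the difference are harmonic. We shall choose $p$ in \S\ref{s55}. Put
\[
D=g-\hat g,\qquad P=u-\hat u,\qquad Q=v-\hat v.
\]
Then $D_x=-2P$ and $\sigma D_y=Q$, where $1/\sigma$ is the mean of $(y^2+\tilde v^2)^{-1/2}$ for $\tilde v$ between $\hat v$ and $v$. Thus $|y|\le\sigma\le\max(\rho,\hat\rho)$. As $P_x=Q_y$, and $Q=0$ on the slit, $D$ satisfies \eqref{weak} with $b=0$. Define
\[
D^r(x,y)=r^{-2}D(rx,r^2y),\qquad\ep(r)=\|D^r\|_{L^2(R<1)}.
\]
Then $\ep(r)\to0$ as $r\to0$.

\begin{prop}\label{order}
There is an integer $k\ge2$, bounded independently of $p$, with the following property. Every sequence $r_j\to0$ has a subsequence along which $D^{r_j}/\ep(r_j)$ converges to $a_\pm Z_k$ on $\pm y>0$, with $(a_+,a_-)\ne(0,0)$. The convergence is in $L^2_{\rm loc}$, and smooth off the axis.
\end{prop}

\begin{proof}
By Lemma \ref{harnack}, $|\Phi^{r/2}(0,1)|\ge C^{-1}|\Phi^r(0,1)|$. So $|\Phi^r(0,1)|\ge r^{k_0}$ for some $k_0$ and all small $r$. Now $\Phi$ can be computed from $(P,Q)$ in place of $(u,v)$. So interior estimates give $|\Phi^r(0,1)|\le C\ep(2r)$, and $\ep(r)\ge C^{-1}r^{k_0}$.

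Suppose multiples of $D^{r_j}$ are bounded in $L^2$ on a ball. By Lemma \ref{moser}(a) they are bounded in $H^1(\R^3)$ on smaller balls. The rescaled $\sigma$ tends to $|y|$, and the axis has zero capacity. So a subsequence converges, in $L^2_{\rm loc}$ and smoothly off the axis, to a pair of harmonic functions.

Put $m(r)=r^2\ep(r)$. For a pair of harmonic functions the corresponding quantity has the form $m(r)^2=\sum_{j\ge0}c_jr^{2j}$ with $c_j\ge0$. If the pair is nonzero and $\gamma\notin\mathbb Z$ then
\[
4^{-\gamma}m(4)^2+4^\gamma m(1)^2-2m(2)^2=\sum c_j4^j(4^{j-\gamma}+4^{\gamma-j}-2)>0.
\]
By compactness it follows that, for small $r$, $m(4r)\le2^\gamma m(2r)$ implies $m(2r)\le2^\gamma m(r)$. So $\log_2\bigl(m(2r)/m(r)\bigr)$ has a limit $k$ along $r=2^{-i}$. The bounds on $\ep$ give $2\le k\le k_0+2$.

Hence $D^{r_j}/\ep(r_j)$ is bounded in $L^2$ on every ball. Limits along dyadic scales have $m(2^i)=2^{ik}$ for all $i\in\mathbb Z$, so $k$ is an integer and they are homogeneous of degree $k$. Other scales are comparable to dyadic ones.
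\end{proof}

Put
\[
\mu(r)=r^{2-k}\ep(r),\qquad L(r)=\log(1/\ep(r)).
\]
By Proposition \ref{order}, $\mu(\lambda r)/\mu(r)$ and $L(\lambda r)/L(r)$ tend to $1$, locally uniformly in $\lambda>0$. In particular $\mu=r^{o(1)}$. From now on $c$ denotes a small positive constant which may decrease from line to line. If $m$ is $\mu\ep^c$, or $\mu$ times powers of $L$ and $\log L$, then for some small $r_0$
\begin{equation}\label{potter}
m(r')\le Cm(r)\max(r'/r,\,r/r')^{1/2}\qquad\text{for }r,r'\le r_0.
\end{equation}

\subsection{Estimates up to the $x$-axis}

In this subsection everything is dilated by a small $r$. We omit the superscript, write $\ep=\ep(r)$, and work on fixed bounded sets. We have $|\hat u_y|\le\delta$ and $|\hat v|\le\delta|y|$, where $\delta=Cr\le\ep^{1/k}$.

\begin{prop}\label{est}
We have $|P|+|Q|\le C\ep$, and
\begin{equation}\label{holder}
|Q(x,y)-t(x')|\le C\ep\bigl(|y|^{1/4}+|x-x'|^{1/2}+\ep^c\bigr).
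\end{equation}
Also $P$ satisfies \eqref{weak} with $\sigma=\rho$, and Lemma \ref{moser}(b) applies to it with $\beta=o(\ep)$.
\end{prop}

\begin{proof}
Lemma \ref{moser}(a) for $D$ gives $\int(P^2+Q^2/\sigma)\le C\ep^2$. By \eqref{CR},
\[
P_x=Q_y,\qquad Q_x=-2(\rho P_y+b),\qquad\text{where }b=(\rho-\hat\rho)\hat u_y .
\]
So $P$ satisfies \eqref{weak} with coefficient $\rho$. As $|b|\le\delta|Q|$ and $\sigma\le2\rho$, Lemma \ref{moser}(a) for $P$ gives
\begin{equation}\label{energy}
\int\bigl(Q^2+Q_y^2+Q_x^2/\rho\bigr)\le C\ep^2 .
\end{equation}
In particular $\int Q^2dx\le C\ep^2$ on every horizontal line.

Let $Y\ge\ep$. Choose lines $y=y_\pm\in\pm[Y,2Y]$ on which $\int Q_x^2/\rho\,dx\le C\ep^2/Y$. Let $m$ be the supremum of $|Q|$ on them. There $\rho\le m+CY$, so $\int Q_x^2dx\le C\ep^2(1+m/\ep)$. The one-dimensional Sobolev inequality gives $m^2\le C\ep^2(1+m/\ep)^{1/2}$. So $m\le C\ep$, and $\int Q_x^2dx\le C\ep^2$ on these lines.

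Given $x_0$, choose lines $x=x_\pm\in x_0\pm[\sqrt Y,2\sqrt Y]$ on which $\int Q_y^2dy\le C\ep^2/\sqrt Y$. On the boundary of the rectangle $[x_-,x_+]\times[y_-,y_+]$ we then have $|Q|\le C\ep$, and the oscillation of $Q$ is at most $C\ep Y^{1/4}$.

Now $v$ attains its extrema over this rectangle on the boundary. For $\nu=2$ this is Theorem \ref{joyce}(a). For $\nu=1$ it holds because $v$ solves an elliptic equation off $K$, and the boundary meets $K$ whenever the rectangle does. Hence
\begin{equation}\label{vbound}
|v|\le C(\ep+\delta|y|).
\end{equation}
Taking $Y=\ep$ shows also that on $|x-x_0|\le\sqrt\ep$, $y_-\le y\le y_+$, we have $|Q|\le C\ep$, and the oscillation of $Q$ is at most $C\ep^{1+c}$.

Next consider the boxes $|x-x_0|\le2\sqrt Y$, $Y/2\le\pm y\le4Y$, for $Y\ge\ep$. There $\rho$ is comparable to $Y$ by \eqref{vbound}, and
\[
\bigl((Q_x+2b)/\rho\bigr)_x+2Q_{yy}=0 .
\]
Rescale a box to unit size. The equation becomes uniformly elliptic, and by \eqref{energy} the Dirichlet integral of $Q$ becomes at most $C\ep^2\sqrt Y$. Let $\bar Q$ be the mean of $Q$. Poincar\'e's inequality and local boundedness \cite[Th.~8.17]{GT} give
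\[
|Q-\bar Q|\le C\ep Y^{1/4}+C\delta\sqrt Y\,|\bar Q|\qquad\text{for }|x-x_0|\le\sqrt Y,\ Y\le\pm y\le2Y.
\]
As $|Q|\le C\ep$ on $y=y_\pm$, we get $|\bar Q|\le C\ep$. So $|Q|\le C\ep$ on the smaller box, and its oscillation there is at most $C\ep Y^{1/4}$. Summing over dyadic $Y$ proves \eqref{holder} for $x=x'$. The general case follows by passing through height $Y=\max(\ep,|x-x'|^2)$.

Finally $|b|\le C\delta\min(\ep,\rho)$. So with $\gamma=1/k$,
\[
b^2/\rho\le C\delta^2\min(\ep,\ep^2/|y|)\le C\ep^{2+\gamma}|y|^{\gamma-1}.
\]
Thus Lemma \ref{moser}(b) applies to $\pm P$ with $\beta=o(\ep)$, and gives $|P|\le C\ep$.
\end{proof}

For $y>0$ let $G(x,y)=\frac12\bigl(D(x,y)-D(x,-y)\bigr)$, which does not depend on $p$. Then $G_x=-U$, and $G_y=\frac12\bigl(w(x,y)+w(x,-y)\bigr)$ has the sign of $V$.

\begin{lem}\label{neck}
If $x$ lies on a neck and $\ep^{1/2}\le y\le1$, then with $t=t(x)$,
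\[
G(x,y)=t\bigl(\log(2y/|t|)+1\bigr)+O\bigl(\ep(y^{1/4}+\ep^c)\bigr).
\]
\end{lem}

\begin{proof}
We have $G=\frac12\int_{-y}^y(w-\hat w)\,dy'$. The range $|y'|\le\ep^2$ contributes $O(\ep^2L)$, both to this and to $\int\arsinh(t/|y'|)\,dy'$. Elsewhere
\[
\bigl|w-\hat w-\arsinh(t/|y'|)\bigr|\le\bigl(|Q-t|+C\delta|Q|\bigr)/|y'| ,
\]
and by \eqref{holder} this integrates to the stated error. Finally
\[
\int_0^y\arsinh(t/y')\,dy'=y\arsinh(t/y)+t\arsinh(y/|t|),
\]
which is $t\bigl(\log(2y/|t|)+1\bigr)+O(|t|^3/y^2)$.
\end{proof}

\subsection{The necks as line charges}

We return to the undilated solution. Write $D_\pm$ for the functions on $\R^3$ given by $D$ on $\pm y>0$, and $\bp=(x,\zeta)$. Put $\tau(x)=t(x)/x^k$ for $0<|x|<r_0$, and $\tau=0$ for $|x|\geq r_0$. By Proposition \ref{est}, $|\tau(x)|\le C\mu(|x|)$. Define
\[
\Gamma_r(\bp,x')=\frac1{|\bp-(x',0)|}-\sum_{j<k}\frac{Z_j(\bp)}{|x'|\,x'^j}-\mathbf 1_{|x'|>r}\frac{Z_k(\bp)}{|x'|\,x'^k}.
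\]
Below, $\mu,\ep,L$ are evaluated at $r$, and $s=\log(1/r)$.

\begin{prop}\label{rep}
There are functions $A(r),B(r)=O(\mu)$ such that for $r/2\le R\le2r$,
\begin{equation}\label{repeq}
D_\pm=(B\pm A)Z_k\mp\int\Gamma_r(\bp,x')\,x'^k\tau(x')\,dx'+O\bigl(r^k\mu\ep^c(r/|\zeta|)^{1/2}\bigr).
\end{equation}
They satisfy
\begin{equation}\label{ode}
\frac{dA}{ds}=-\tau(r)-\tau(-r)+O(\mu\ep^c),\qquad\frac{dB}{ds}=O(\mu\ep^c).
\end{equation}
\end{prop}

\begin{proof}
Write $Q=|y|D_y+E$, where $E=(1-|y|/\sigma)Q$. For smooth axially symmetric $\chi$ of compact support, $P_x=Q_y$ gives
\[
\int_{y>0}(D_x\chi_x+2yD_y\chi_y)=-2\int t(x)\chi(x,0)\,dx-2\int_{y>0}E\chi_y ,
\]
and there is a similar formula on $y<0$. That is,
\[
\Delta D_\pm=\pm4\pi t\,\mathcal H^1|_{\rm axis}+\mathrm{div}X_\pm,\qquad\text{where }|X_\pm|=2|E|/|\zeta|.
\]
After dilating, \eqref{vbound} gives $1-|y|/\sigma\le C\min(1,\ep/|y|+\delta)\le C\ep^c|y|^{-1/4}$. So on the sphere $R=r$,
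\begin{equation}\label{X}
|X_\pm|\le Cr^{k-1}\mu\ep^c(r/|\zeta|)^{3/2}.
\end{equation}

Expand $|\bp-\bq|^{-1}=\sum_jH_j(\bp,\bq)$, where $H_j$ is a harmonic polynomial of degree $j$ in $\bp$ and is homogeneous of degree $-j-1$ in $\bq$. For $\bq=(x',0)$ we have $H_j=Z_j(\bp)/(|x'|x'^j)$. Put $\Gamma=|\bp-\bq|^{-1}-\sum_{j<k}H_j$ and
\[
W_\pm(\bp)=\mp\int_{-r_0}^{r_0}\Gamma\bigl(\bp,(x',0)\bigr)t(x')\,dx'+\frac1{4\pi}\int_{|\bq|<r_0}\nabla_\bq\Gamma\cdot X_\pm\,d\bq .
\]
The integrals converge at $\bq=0$ by \eqref{potter}, and $D_\pm-W_\pm$ is harmonic for $R<r_0$.

In both integrals, split off the contribution of $H_k$ from the region $|\bq|>r$. By axial symmetry it is a multiple of $Z_k$, with coefficient $O(r^{-1/2})$. What remains of the first integral is the integral in \eqref{repeq}. In the second, the remaining kernel is
\[
O(r^{k-1}|\bq|^{-k-1})\ \text{ for }|\bq|\le r/4,\qquad O(r^{k+1}|\bq|^{-k-3})\ \text{ for }|\bq|\ge4r,
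\]
and $O(|\bp-\bq|^{-2})$ in between. By \eqref{potter} and \eqref{X}, the first two regions contribute $O(r^k\mu\ep^c)$. In the third we integrate first along the axis, and use $\int_{\R^2}|\zeta-\zeta'|^{-1}|\zeta'|^{-3/2}d\zeta'=C|\zeta|^{-1/2}$. This gives the error term in \eqref{repeq}.

So the harmonic function $D_\pm-W_\pm$ is $O(r^{k-1/2})$ in mean square on $R\approx r$. It is therefore a constant multiple of $Z_k$ plus $O(R^{k+1})$, and $r=O(\mu\ep^c)$. This proves \eqref{repeq}. Differentiating the coefficient of $Z_k$ in $r$ gives \eqref{ode}. Evaluating \eqref{repeq} at a point off the axis with $Z_k\neq0$ gives $A,B=O(\mu)$.
\end{proof}

\subsection{An equation for the size of the neck}\label{s54}

Let $x=\pm r$ lie on a neck. We compare Lemma \ref{neck} with \eqref{repeq} at $|\zeta|=\theta r$. Here $\theta=\ep^c$, where $c\le\frac18$ is at most the exponent in \eqref{repeq}. Substituting $x'=xz$ gives
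\[
\tau(x)\Bigl(\log\frac{\theta^2x^2}{|t(x)|}+1\Bigr)+\int\tau(xz)\,\mathcal K(z)\,dz=A(r)+O(\mu\ep^{c/2}),
\]
where $\mathcal K(z)=z^k\,\Gamma_1\bigl((1,\theta,0),z\bigr)$. We have $|\mathcal K|\le C/(|z-1|+\theta)$ for $|z-1|\le\frac12$, and $|\mathcal K|\le C/(1+z^2)$ elsewhere. By polynomial division, up to an error of $L^1$ norm $O(\theta)$,
\[
\mathcal K(z)=\frac1{\sqrt{(z-1)^2+\theta^2}}-\frac{\mathbf 1_{|z|>1}}{|z|}-2\cdot\mathbf 1_{0<z<1}\,(1+z+\cdots+z^{k-1}).
\]
So with $h_k=1+\frac12+\cdots+\frac1k$,
\[
\int_0^\infty\mathcal K=\log(4/\theta^2)-2h_k+O(\theta),\qquad\int_{-\infty}^0\mathcal K=O(\theta).
\]
We obtain the basic equation
\begin{equation}\label{star}
\tau(x)\Bigl(\log\frac{4x^2}{|t(x)|}+1-2h_k\Bigr)+I(x)=A(r)+O(\mu\ep^c).
\end{equation}
Here $I(x)=\int\bigl(\tau(xz)-\tau(x)\bigr)\mathcal K(z)\,dz$, taken over $\R$ if $\nu=2$ and over $(0,\infty)$ if $\nu=1$.

By \eqref{holder}, $|\tau(xz)-\tau(x)|\le C\mu(|z-1|^{1/2}+\ep^c)$ for $|z-1|\le\frac12$. With \eqref{potter} this gives $I=O(\mu)$. Splitting the integral at $|z-1|=L^{-6}$ also shows that for $L^{-3}\le\omega\le1$,
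\begin{equation}\label{boot}
|\tau(xz)-\tau(x)|\le C\mu\omega\max(|z|,|z|^{-1})^{1/2}\quad\text{implies}\quad I=O(\mu\omega\log L),
\end{equation}
where $z$ runs over the range of integration.

Now $\log(x^2/|t|)=L+\log(\mu/|\tau|)\ge L-C$. So \eqref{star} gives $\tau=O(\mu/L)$. Then \eqref{boot} applies with $\omega=1/L$, and \eqref{star} improves to
\begin{equation}\label{first}
\tau(x)=A(r)/L+O(\mu L^{-2}\log L)\qquad\text{on each neck.}
\end{equation}
The integral in \eqref{repeq} is now $O\bigl(r^k\mu L^{-1}\log(4r/|\zeta|)\bigr)$. So in Proposition \ref{order} we have $a_\pm=\lim(B\pm A)/\mu$, and $|A|+|B|$ is comparable to $\mu$.

\subsection{Solving the equation}\label{s55}

\begin{lem}\label{choose}
We can choose $p$, of degree less than $k$, so that $|A|$ is comparable to $\mu$ and $B=o(\mu)$.
\end{lem}

\begin{proof}
Start with $p=0$. Suppose $k\ge3$. Then $\mu\ep^c=O(r^{c/2})$, so by \eqref{ode} $B$ tends to a limit $B_\infty$, and $B-B_\infty=o(\mu)$. By \eqref{change} we can add a multiple of $x^{k-1}$ to $p$ so as to remove $B_\infty Z_k$ from $D$. Then either $k$ is unchanged and the new $B_\infty$ is zero, or $k$ increases and we repeat. The process stops because $k$ is bounded.

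Suppose $k=2$, so that $\mu=\ep$, and that $A/\mu\to0$ along a sequence $r_j$. Put $B_j=B(r_j)$. Then $(u^{r_j},v^{r_j})/B_j\to-(x,y)$ off the axis. The convergence of $v^{r_j}/B_j$ is locally uniform by \eqref{holder}. The function $u^{r_j}/B_j+x$ is bounded, tends to zero in $L^2$, and satisfies \eqref{weak} with $b=0$. So it tends to zero locally uniformly, by Lemma \ref{moser}(b). Now Corollary \ref{rot}, with $-B_j$ as the constant, shows that $\pi/2$ is admissible. This contradicts Theorem \ref{tangent}.

So $|A|$ is comparable to $\mu$. By \eqref{ode} and \eqref{first}, $|dA/ds|$ is comparable to $\mu/L$, and $dA/ds$ has the opposite sign to $A$. Hence $dB/dA\to0$. Since $A,B\to0$, we get $B=o(\mu)$.
\end{proof}

Change the sign of $(u,v)$ if necessary so that $A>0$. Then \eqref{ode} and \eqref{first} give
\begin{equation}\label{logA}
\frac{d\log A}{ds}=-\frac\nu L+O\Bigl(\frac{\log L}{L^2}\Bigr),\qquad L=(k-2)s-\log A+O(1).
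\end{equation}

\emph{The case $k\ge3$.} Here $L\sim(k-2)s$, so \eqref{logA} first gives $\log A=O(\log s)$. It then gives
\[
\frac{d\log A}{ds}=-\frac{\nu}{(k-2)s}+O(s^{-2}\log s).
\]
Hence $A=(k-2)\Lambda s^{-\nu/(k-2)}\bigl(1+O(s^{-1}\log s)\bigr)$ for some $\Lambda>0$. Part (a) of Theorem \ref{main} follows from \eqref{first}.

\emph{The case $k=2$.} We need one more order. By \eqref{first}, $\tau$ equals $A/\log(1/A)$ on each neck, up to $O(\mu L^{-2}\log L)$. The $s$-derivative of $A/\log(1/A)$ is $O(\mu L^{-2})$. So by \eqref{potter} we can apply \eqref{boot} with $\omega=L^{-2}\log L$. As $h_2=\frac32$, equation \eqref{star} becomes
\[
\tau\bigl(\log(4/\tau)-2\bigr)=A\bigl(1+O(L^{-2}\log^2L)\bigr).
\]
Define $\ell\sim L$ by $A=4e^{-3-\ell}(\ell+1)$. Then $\tau=4e^{-3-\ell}\bigl(1+O(\ell^{-2}\log^2\ell)\bigr)$. Also $dA/ds=-4e^{-3-\ell}\ell\,d\ell/ds$. So \eqref{ode} reads
\[
\ell\,\frac{d\ell}{ds}=\nu+O(\ell^{-2}\log^2\ell).
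\]
Therefore $\ell^2=2\nu s+O(\log^3s)$, and $\ell=\sqrt{2\nu s}+O(s^{-1/2}\log^3s)$. This proves (a).

In both cases $A\sim A_0$. By Lemma \ref{choose}, $D^r/(r^{k-2}A)\to\sgn(y)Z_k$ smoothly off the axis. Since $P=-D_x/2$ and $Q=\sigma D_y$, this and Proposition \ref{est} prove (b).

\subsection{Computing the multiplicity}

It remains to show that $n=k-1+\nu/2$. We follow $\Phi$ along the curve $R=r$, $y\geq0$. Fix a small $\eta>0$. On $y\ge\eta x^2$, $\Phi$ is asymptotic to $A\cdot(-\pd_xZ_k,2y\pd_yZ_k)$. On $R=1$ we have
\begin{equation}\label{legendre}
(-\pd_xZ_k,\,2y\pd_yZ_k)=-\bigl(k\mathsf P_{k-1}(x),\,(1-x^2)\mathsf P'_{k-1}(x)\bigr).
\end{equation}
As $\mathsf P_{k-1}$ has $k-1$ simple zeroes in $(-1,1)$, this vector turns through $(k-1)\pi$. So we must show that the thin sector $0\le y\le\eta x^2$ contributes an angle close to $0$ at a slit, and close to $\pi/2$ at a neck.

At a slit, apply Lemma \ref{moser}(b) on each side to $\pm P$ minus a constant, using Proposition \ref{est}. It shows that $U$ keeps the sign of $-\pd_xZ_k$ up to the slit. As $V=0$ on the slit, the contribution is small.

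For a neck, the symmetries let us assume that it lies in $x>0$ and that $A>0$. We claim that $G>0$ in the open sector near the origin. Dilate so that $x=1$. By \eqref{first}, $t$ is positive and comparable to $\ep/L$. So for $|y|\le L^{-5}$, \eqref{holder} gives $Q>0$, and hence $G>0$. For $L^{-5}\le y\le\eta$, \eqref{repeq} gives $G=r^{k-2}AZ_k+O(\ep L^{-1}\log L)>0$.

Suppose that $V=0$ and $U>0$ at points of the sector arbitrarily close to the origin. Starting from one of them, use Lemma \ref{local} to follow arcs of $\{V=0\}$ along which $U$ decreases to $0$. The path cannot meet the axis, where $V>0$, nor the parabola, where $U<0$. It cannot reach a fixed outer edge of the sector, where $|\Phi|$ is bounded below. So it tends to the origin. Along it $G_y=0$, so $dG=-U\,dx$. At a point of the path where $x$ takes its largest value $x_1$, integration by parts from the origin gives
\[
G=\int(x-x_1)\,dU\le0,
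\]
a contradiction.

So across the sector $\Phi$ moves from the positive $V$-axis to near the negative $U$-axis, without meeting the positive $U$-axis. The contribution is close to $\pi/2$. This completes the proof of Theorem \ref{main}.\qed

\section{Singularities exist with all half-integer multiplicities}\label{s6}

\subsection{Constructing singularities with one neck}

All integer multiplicities occur, by \cite[Cor.~9.10]{J3}. Here are the others.

\begin{thm}\label{exist}
For each integer $m\ge1$ there is a generalized solution with $\nu=1$ for which $0$ is a singular point of $N$, of multiplicity $m+\frac12$.
\end{thm}

\begin{proof}
Let $\mathbb D$ be the open unit disc, and $\mathcal O=\mathbb D\setminus((-1,0]\times\{0\})$. Choose smooth functions $\varphi_0,\ldots,\varphi_m\ge0$ on $\overline{\mathbb D}$ which are even in $y$ and vanish near the $x$-axis. We require their restrictions to the upper semicircle to be nonzero and supported in disjoint arcs. For $\mathbf c\in\R^{m+1}$ put $\varphi_{\mathbf c}=\sum c_i\varphi_i$. This changes sign at most $m$ times on the semicircle.

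\emph{Step 1: a regularized problem.} Fix $a\in(0,1)$, and put $\rho_a=(v^2+y^2+a^2)^{1/2}$. Let $\mathcal X$ be the space of continuous functions on $\overline{\mathbb D}$ which are even in $y$. For $v\in\mathcal X$ let $\mathcal T(v,\mathbf c)$ be the solution $h\in\varphi_{\mathbf c}+H^1_0(\mathcal O)$ of
\[
(h_x/\rho_a)_x+2h_{yy}=0.
\]
It is H\"older continuous on $\overline{\mathbb D}$ by the De Giorgi--Nash estimates. To see this at the tip of the slit, use the bi-Lipschitz change of variables that halves the polar angle. So $\mathcal T$ is a continuous, compact, odd map into $\mathcal X$.

Put $x_i=ia/2m$ for $i=1,\ldots,m$. The map
\[
(v,\mathbf c)\mapsto\bigl(v-\mathcal T,\ \mathcal T(x_1,0),\ldots,\mathcal T(x_m,0),\,0\bigr),\qquad\mathcal T=\mathcal T(v,\mathbf c),
\]
is an odd compact perturbation of the identity of $\mathcal X\times\R^{m+1}$, with values in a hyperplane. By Borsuk's theorem \cite[Th.~8.3]{De} it has a zero $(v^a,\mathbf c^a)$ on the unit sphere. The maximum principle gives $\|v^a\|\le C|\mathbf c^a|$, so $|\mathbf c^a|$ is bounded away from $0$.

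Define $u^a$ on $\mathcal O$ by $u^a_x=v^a_y$ and $v^a_x=-2\rho_au^a_y$, with $u^a=0$ on the positive $x$-axis. It is odd in $y$, and satisfies \eqref{weak} with $\sigma=\rho_a$ and $b=0$. By the De Giorgi--Nash estimates it is continuous up to each side of the slit, and at the tip. The map $(u^a,v^a)$ vanishes at the $m$ points $(x_i,0)$.

\emph{Step 2: the limit $a\to0$.} Testing with $v^a-\varphi_{\mathbf c^a}$ gives
\[
\int\bigl((v^a_x)^2/\rho_a+2(v^a_y)^2\bigr)\le C,
\]
uniformly in $a$. So the $v^a$ have bounded Dirichlet integral. By the Courant--Lebesgue lemma and the maximum principle they are equicontinuous on $\overline{\mathbb D}$. Pass to a subsequence with $v^a\to v$ uniformly and $\mathbf c^a\to\mathbf c\ne0$.

The same estimate bounds the Dirichlet integral of $u^a$ in $\R^3$. For $0<x'<x''$ and small $y>0$,
\[
-2\int_{x'}^{x''}u^a(x,y)\,dx=\biggl[\int_0^y\arsinh\frac{v^a}{\sqrt{y'^2+a^2}}\,dy'\biggr]_{x'}^{x''}=O\bigl(y\log(1/y)\bigr),
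\]
uniformly in $a$. So $u^a$ is bounded in $L^2$ near the origin by Poincar\'e's inequality, and uniformly bounded there by Lemma \ref{moser}(b).

A further subsequence therefore converges to a generalized solution $(u,v)$ near the origin, smoothly off $K$. It has $t=0$ for $x\le0$, and $u(x,0\pm)=0$ for $x>0$. Also $\Phi=2(u,v)\not\equiv0$, since $v$ is analytic in the upper half-disc and has nonzero boundary values. By Theorem \ref{isol}, the positive half-axis is a neck and the negative one is a slit.

\emph{Step 3: $n\ge m+\frac12$.} Fix a small upper half-disc. On its semicircle $(u^a,v^a)\to(u,v)$ uniformly away from the slit. Near the end on the slit, $u^a$ has the sign of $u(x,0+)\ne0$ for small $a$, by Lemma \ref{moser}(b). So $(u^a,v^a)$ also turns through $n\pi$ along the semicircle. It maps the diameter into the cross $\{uv=0\}$. Counting crossings of the four diagonal rays, we see that for small $\delta>0$ its degrees over the four points $(\pm\delta,\pm\delta)$ add up to $2n$.

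All preimages of these points count positively, by Lemma \ref{local}. Each of the four points has a preimage near each $(x_i,0)$. By the symmetry in $y$, at least two of these lie in $y>0$. Hence $2n\ge2m$, and so $n\ge m+\frac12$.

Suppose $N$ were nonsingular at $0$. Its tangent plane would be some $\Pi^\phi_\pm$, so the argument of $z_1z_2=v+iy$ would be nearly constant on $N\setminus F$ near $0$. As $y$ takes both signs, $v$ would have one sign off the slit, giving $|n|=\frac12$. So $0$ is a singular point.

\emph{Step 4: $n\le m+\frac12$.} Theorems \ref{tangent} and \ref{main} now apply, with $n=k-\frac12$. Since $u(x,0)=0$ for $x>0$, we have $\psi=0$ and $\hat u=\hat v=0$. By \eqref{legendre}, $y\pd_yZ_k$ is negative next to the positive $x$-axis and changes sign $k-2$ times on the upper half of $R=1$. On the axis itself, $t$ has the sign of $A$. So $k$ arcs leave the origin in $y\geq0$ on which $v$ is alternately positive and negative.

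By the maximum principle, each arc can be continued to the upper unit semicircle without $v$ vanishing. Consecutive paths cannot meet, so their endpoints occur in the same order. Thus $\varphi_{\mathbf c}$ changes sign at least $k-1$ times, and $k\le m+1$.
\end{proof}

Combining Proposition \ref{current} with Theorems \ref{isol}, \ref{tangent}, \ref{main} and \ref{exist} gives our classification.

\begin{thm}\label{final}
Let $N$ be an SL integral current without boundary near $0\in\C^3$, invariant under \eqref{act} and singular at $0$. Suppose either that $N$ is given by a singular solution of \eqref{CR}, or that some tangent cone at $0$ is $\Pi^\phi_+\cup\Pi^\phi_-$ with multiplicity one. Then one of the following holds.
\begin{itemize}
\item[\rm(a)] Near $0$, $N$ is the union of two nonsingular SL 3-folds.
\item[\rm(b)] The singular point is isolated and has multiplicity $1$, and the tangent cone is a Harvey--Lawson cone.
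\item[\rm(c)] The singular point is isolated and has multiplicity $n\in\{\frac32,2,\frac52,\ldots\}$. The tangent cone is a unique pair of planes, and after a rotation $N$ has the asymptotic form of Theorem \ref{main}. Near $0$, $N$ is homeomorphic to the cone on $T^2$ if $n$ is an integer, and to $\R^3$ otherwise.
\end{itemize}
Every value of $n$ occurs, with either sign, and with every $\Lambda>0$ when $n>2$.
\end{thm}

For the topological statement, note that the link of $0$ is made of $\mathrm U(1)$-orbits over a circle if $\nu=2$. If $\nu=1$ it is made of orbits over an interval, and these collapse at both ends. Dilating by $r$ multiplies $\Lambda$ by $r^{k-2}$, which gives the last assertion.

\subsection{Discussion}

Theorem \ref{main} bears out the picture suggested in \cite[\S9.4]{J3}. For integer $n\ge2$ the singularity is approximated by a symmetric solution depending on $n$ parameters: the value $u(0,0)$, the angle $\psi$, and the $n-2$ coefficients of $p$. In the frame $\psi$ we have $u(x,0)=p(x)+o(|x|^{n-1})$. The first term that distinguishes $N$ from a union of two nonsingular sheets has one further parameter $\Lambda$ when $n>2$. When $n\le2$ it has none beyond a sign. Theorem \ref{tangent} also rules out the angle $\psi=\pi/2$, which was left open in \cite[\S8]{J3}.

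Our classification does not cover every invariant SL current. We have not treated tangent cones in which a plane has multiplicity greater than one, nor other cones whose image is multi-valued. The main obstacle to extending Theorem \ref{isol} to these is a version of Lemma \ref{slit} for multi-valued solutions, whose branch points might accumulate on the axis. We also do not know whether \eqref{intro} holds without $\mathrm U(1)$-symmetry.

\end{document}
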